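\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\cH{\mathcal H}
\def\cA{\mathcal A}
\def\cut{\mathfrak c}
\def\Si{\Sigma}
\def\Om{\Omega}
\def\de{\delta}
\def\ep{\epsilon}
\def\si{\sigma}
\def\bn{\overline\nabla}
\def\dv{\operatorname{div}}
\def\Ric{\operatorname{Ric}}

\begin{document}

\title[Splitting and Bernstein type theorems]{Splitting and Bernstein type theorems on manifolds of cubic volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complete manifold of nonnegative Ricci curvature whose geodesic balls satisfy $\int^\infty r^2/\mathrm{Vol}(B_r)\,dr=\infty$. We prove that any area-minimizing boundary $M$ in $X$ splits $X$ isometrically as $M\times\R$. We also prove, in every dimension, that entire minimal graphs over a complete manifold of nonnegative sectional curvature and at most cubic volume growth are totally geodesic. The exponent three is sharp in both theorems, and the second one fails for positive Ricci curvature already in dimension three.
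\end{abstract}

\maketitle

\section{Introduction}

Let $\Si$ be a complete non-compact Riemannian manifold of dimension $n\ge2$, and let $D$ be its connection. A \emph{minimal graphic function} on $\Si$ is a smooth solution of
\begin{equation}\label{MSE}
\dv\left(\frac{Du}{\sqrt{1+|Du|^2}}\right)=0
\end{equation}
on all of $\Si$. Its graph is an area-minimizing boundary in $\Si\times\R$. Here an \emph{area-minimizing boundary} in a complete manifold $X$ is the support, assumed nonempty, of the perimeter measure of a set whose perimeter cannot be lowered by a compactly supported change. We ask on which manifolds these objects must be trivial, when nothing is assumed about their position or growth. All manifolds are connected, and $V(r)$ is the volume of the geodesic ball $B_r(p)$ about a fixed point $p$.

In Euclidean space the answer is classical. Solutions of \eqref{MSE} on $\R^n$ are affine for $n\le7$, by the work of Bernstein, Fleming \cite{Fl}, De Giorgi \cite{DG}, Almgren \cite{Al} and Simons \cite{Si}, and this fails for $n\ge8$ \cite{BDG}. In all dimensions, Bombieri-De Giorgi-Miranda \cite{BGM} proved that positive solutions are constant.

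The last result is well understood on manifolds. After the work of Rosenberg-Schulze-Spruck \cite{RSS}, it was extended to all complete manifolds of nonnegative Ricci curvature by Ding \cite{D1} and by Colombo-Magliaro-Mari-Rigoli \cite{CMMR}. Ding \cite{D2} later allowed the negative part of $u$ to grow sublinearly. Under nonnegative sectional curvature, Colombo-Gama-Mari-Rigoli \cite{CGMR} showed that $D^2u=0$ if $u$ grows at most linearly on one side.

Much less is known when $u$ is unrestricted. One has $D^2u=0$ if $\Si$ has nonnegative Ricci curvature and is parabolic, that is, $\int^\infty r/V(r)\,dr=\infty$ \cite[Theorem 6]{CGMR}. On the other hand, Ding-Jost-Xin \cite{DJX1} found nonconstant solutions on positively curved manifolds of each dimension $n\ge4$. The question of which manifolds satisfy the Bernstein theorem is raised in \cite[Question 1]{CGMR}, where it is described as open even under nonnegative sectional curvature.

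For general area-minimizing boundaries, the expected conclusion is a splitting of $X$, as in the theorem of Cheeger-Gromoll \cite{CG} for lines. In 1990, Anderson \cite{An} split the universal cover of $X$ assuming nonnegative Ricci curvature, at most cubic volume growth and an upper bound on the sectional curvature (for dimension three, see also \cite{AR,Liu}). Cucinotta-Magnabosco \cite{CM} removed the upper bound when the sectional curvature is nonnegative and the volume growth is quadratic. They also showed that $M$ is totally geodesic if the Ricci curvature is nonnegative and
\begin{equation}\label{INT}
\int_1^\infty\frac{r^2}{V(r)}\,dr=\infty,
\end{equation}
and they suggested that these should be the optimal hypotheses for the splitting. Our first theorem confirms this.

\begin{theorem}\label{Split}
Let $X$ be a complete manifold of nonnegative Ricci curvature satisfying \eqref{INT}, and let $M$ be an area-minimizing boundary in $X$. Then $M$ is smooth, and there is an isometry from $X$ onto $M\times\R$ which takes $M$ to $M\times\{0\}$.
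\end{theorem}

For $X=\Si\times\R$, the condition \eqref{INT} says that $\Si$ is parabolic. For graphs we gain one more order of volume growth. This gives a Bernstein theorem with no restriction on the solution or on the dimension.

\begin{theorem}\label{Bern}
Let $\Si$ be a complete manifold of nonnegative sectional curvature with
\begin{equation}\label{CUB}
\liminf_{r\to\infty}\frac{\log V(r)}{\log r}\le3.
\end{equation}
Then every minimal graphic function $u$ on $\Si$ satisfies $D^2u=0$. Thus either $u$ is constant, or $\Si$ is a Riemannian product $\Si'\times\R$ and $u$ is an affine function of the second factor.
\end{theorem}

The next theorem shows that the volume conditions are sharp, and that Ricci curvature cannot replace sectional curvature in Theorem \ref{Bern}. Note that a manifold of positive Ricci curvature does not split off a line.

\begin{theorem}\label{Ex}
For each $\ep>0$ there are complete metrics with the following properties, the volume bounds being for large $r$.
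\begin{enumerate}
\item[(i)] A metric on $\R^4$ of positive Ricci curvature with $V(r)\le Cr^3(\log r)^{1+\ep}$, which admits an area-minimizing boundary.
\item[(ii)] A metric on $\R^4$ of positive sectional curvature with $V(r)\le Cr^{3+\ep}$, which admits a nonconstant minimal graphic function.
\item[(iii)] A metric on $\R^3$ of positive Ricci curvature with $V(r)\le Cr^{2+\ep}$, which admits a minimal graphic function of superlinear growth.
\item[(iv)] A metric on $\R^3$ of positive Ricci curvature, bi-Lipschitz to the Euclidean one, which admits a nonconstant minimal graphic function with bounded gradient.
\end{enumerate}
\end{theorem}

Examples with positive Ricci curvature and bounded gradient were known for $n\ge4$ \cite[Proposition 9]{CGMR}, and (iv) settles the remaining dimension.

We mention one consequence. If $\Si$ has nonnegative sectional curvature and scalar curvature at least $1$, then $V(r)\le Cr^{n-2}$ by Petrunin \cite{Pe}. So the Bernstein theorem holds in this class for $n\le5$. It fails for every $n\ge6$, by taking the product of (ii) with a unit sphere.

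The proof of Theorem \ref{Bern} needs a flatness theorem of De Giorgi type whose constants depend only on the dimension. It requires neither a lower volume bound (compare Mondino-Semola \cite{MS}) nor that $M$ be a graph (compare \cite{D2}).

\begin{theorem}\label{Flat}
There are $\ep_0,C_0>0$ depending only on $n$ with the following property. Let $\Si$ be a complete non-compact $n$-manifold of nonnegative Ricci curvature, and let $M$ be an area-minimizing boundary in $\Si\times\R$. Suppose that, for some $R>0$ and $\ep\in(0,\ep_0]$, the sets $B_R(p)\times(\ep R,R)$ and $B_R(p)\times(-R,-\ep R)$ lie on opposite sides of $M$. Then $M\cap\big(B_{R/2}(p)\times(-R,R)\big)$ is the graph of a function on $B_{R/2}(p)$ with Lipschitz constant at most $C_0\ep$.
\end{theorem}

Theorems \ref{Split} and \ref{Bern} both rest on Lemma \ref{Key}, which bounds by a capacity the area of the part of $M$ where normal geodesics stop minimizing before a given time. The stability inequality sees the ambient curvature only along $M$, whereas this inequality sees it at a finite distance. Under \eqref{INT} it produces a line orthogonal to $M$. For a steep graph over a manifold with \eqref{CUB}, we average it in the vertical direction, in the spirit of De Giorgi's reduction \cite{DG}. This produces two large, almost tangent balls on which $u$ is very positive and very negative. Theorem \ref{Flat} then forces the graph to have a vertical tangent plane, which is impossible.

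\section{Area and volume estimates near area-minimizing boundaries}

In Sections 2--5, $X$ is a complete $(n+1)$-manifold of nonnegative Ricci curvature with connection $\bn$, and $M$ is an area-minimizing boundary in $X$. We write $\cH^k$ for Hausdorff measure. Unless otherwise stated, $c$ and $C$ are positive constants depending only on $n$.

The set $X\setminus M$ is the disjoint union of two open perimeter minimizing sets, which we call the \emph{sides} of $M$. The regular part $M^*$ of $M$ is a smooth minimal hypersurface, and $\cH^n(M\setminus M^*)=0$. A point of $M$ which is nearest to some point of $X\setminus M$ belongs to $M^*$, since a minimizing tangent cone contained in a half-space is a hyperplane. See \cite{Gi} for these facts.

Let $\Om$ be a side of $M$. Let $U$ be a ball, or the product of a ball and an interval when $X=\Si\times\R$. For almost every choice of the radius and of the interval, comparing $\Om$ with $\Om\setminus U$ gives
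\begin{equation}\label{comp}
\cH^n(M\cap U)\le\cH^n(\Om\cap\partial U).
\end{equation}
By the Bishop-Gromov inequality, it follows that for all $r>0$
\begin{equation}\label{ball}
\cH^n(M\cap B_r(p))\le\frac{n+1}r\,\cH^{n+1}(B_r(p)),
\end{equation}
and, if $X=\Si\times\R$ and $p\in\Si$,
\begin{equation}\label{cyl}
\cH^n\big(M\cap(B_r(p)\times(a,b))\big)\le\Big(2+\frac{n(b-a)}r\Big)\cH^n(B_r(p)).
\end{equation}
When $M$ is an entire minimal graph, we also use the lower bound of Ding \cite[Section 3]{D1}:
\begin{equation}\label{low}
\cH^n(M\cap B_r(\bar x))\ge c\,\cH^n(B_r(x))\qquad\text{for }\bar x=(x,u(x)),\ r>0.
\end{equation}

Let $d_M$ be the distance to $M$. For $x\in M^*$, let $\gamma_x$ be the unit speed geodesic which leaves $x$ orthogonally into $\Om$. The \emph{cut distance} on this side is
$$\cut(x)=\sup\{\tau>0\,|\ d_M(\gamma_x(\tau))=\tau\}\in(0,\infty].$$
The map $(x,\tau)\mapsto\gamma_x(\tau)$ is injective on $\{0<\tau<\cut(x)\}$. Its image has full measure in $\Om$, because nearest points are regular. Let $J_x(\tau)$ be its Jacobian. Then $J_x(0)=1$, $J_x'(0)=0$ by minimality, and $(\log J_x)''\le0$ on $(0,\cut(x))$ by the Riccati equation. So, as in Heintze-Karcher \cite{HK},
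\begin{equation}\label{polar}
\int_\Om h=\int_{M^*}\int_0^{\cut(x)}h(\gamma_x(\tau))J_x(\tau)\,d\tau\,d\cH^n(x),\qquad J_x(0)=1,\quad J_x'\le0,
\end{equation}
for integrable $h$. We apply this on both sides. If a Borel set $U$ lies in $\{d_M<\si\}$, and all points of $M$ nearest to points of $U$ lie in $S$, then
\begin{equation}\label{tube}
\cH^{n+1}(U)\le2\si\,\cH^n(S).
\end{equation}

\section{An inequality for the cut distance and the splitting theorem}

\begin{lemma}\label{Key}
Let $\cut$ be the cut distance on a side $\Om$ of $M$. Let $T>0$, and let $S\subset M$ be a Borel set. Suppose that $\varphi:X\to[0,1]$ is Lipschitz, has compact support, and equals $1$ at all points within distance $T$ of $S$. Then
\begin{equation}\label{key}
\cH^n\big(\{x\in S\cap M^*|\ \cut(x)\le T\}\big)\le2T\int_{\{d_M<2T\}}|\bn\varphi|^2.
\end{equation}
\end{lemma}

\begin{proof}
Put $f=\max\{2T\varphi-d_M,0\}$. For almost every $s>0$, comparing $\Om$ with $\Om\setminus\{f>s\}$ gives $\cH^n(M\cap\{f>s\})\le\cH^n(\Om\cap\{f=s\})$. By the co-area formula,
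\begin{equation}\label{trace}
\int_Mf\le\int_\Om|\bn f|.
\end{equation}
Almost everywhere on $\Om\cap\{f>0\}$ we have $|\bn d_M|=1$ and $\bn f+\bn d_M=2T\bn\varphi$, so
$$|\bn f|\le\tfrac12\big(1+|\bn f|^2\big)=-\langle\bn f,\bn d_M\rangle+2T^2|\bn\varphi|^2.$$
Moreover $\bn f=0$ almost everywhere on $\{f=0\}$, and $d_M<2T$ on $\{f>0\}$. Hence \eqref{trace} implies
\begin{equation}\label{defect}
\int_Mf+\int_\Om\langle\bn f,\bn d_M\rangle\le2T^2\int_{\{d_M<2T\}}|\bn\varphi|^2.
\end{equation}
Write $f_x=f\circ\gamma_x$. By \eqref{polar}, the left side of \eqref{defect} is the integral over $M^*$ of
$$I(x)=f_x(0)+\int_0^{\cut(x)}f_x'J_x\,d\tau=f_x(\cut(x))J_x(\cut(x))+\int_0^{\cut(x)}f_x\,(-J_x')\,d\tau.$$
If $\cut(x)=\infty$, then $\gamma_x$ eventually leaves the support of $f$, and the boundary term is absent. In all cases $I(x)\ge0$. If $x\in S$ and $\cut(x)\le T$, then $f_x\ge T$ on $[0,\cut(x)]$, and therefore $I(x)\ge TJ_x(0)=T$. Now \eqref{key} follows from \eqref{defect}.
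\end{proof}

\begin{proof}[Proof of Theorem \ref{Split}]
Fix a side of $M$ and $T\ge1$, and let $S=M\cap B_T(p)$. Put $\rho_i=2^iT$ and $b_i=\rho_i^3/V(\rho_i)$. By \eqref{INT}, $\sum_ib_i=\infty$. From \eqref{tube}, \eqref{ball} and volume doubling, for $i\ge1$ we have
$$\cH^{n+1}\big(\{d_M<2T\}\cap B_{\rho_{i+1}}(p)\big)\le4T\,\cH^n\big(M\cap B_{\rho_{i+2}}(p)\big)\le CT\,\frac{V(\rho_i)}{\rho_i}.$$
Given $m\ge1$, let $\varphi$ be the function of $d(p,\cdot)$ which equals $1$ on $[0,\rho_1]$, decreases linearly by $b_i/(b_1+\dots+b_m)$ on $[\rho_i,\rho_{i+1}]$ for $1\le i\le m$, and vanishes afterwards. Then
$$\int_{\{d_M<2T\}}|\bn\varphi|^2\le\frac{CT}{(b_1+\dots+b_m)^2}\sum_{i=1}^m\frac{b_i^2V(\rho_i)}{\rho_i^3}=\frac{CT}{b_1+\dots+b_m}.$$
Letting $m\to\infty$ in Lemma \ref{Key}, we get $\cut>T$ almost everywhere on $S$. Since $T$ and the side are arbitrary, there is a point of $M^*$ at which both cut distances are infinite.

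Let $\gamma:\R\to X$ be the normal geodesic through this point, and let $\bar d$ be the signed distance to $M$, so that $\bar d(\gamma(\tau))=\tau$ for all $\tau\in\R$. Since $\bar d$ is $1$-Lipschitz, $\gamma$ is a line. By \cite{CG}, $X=Z\times\R$ with $\gamma(\tau)=(z_0,\tau)$. For any $(z,t)\in X$ and $\tau>0$,
$$\tau-\sqrt{d(z,z_0)^2+(\tau-t)^2}\le\bar d(z,t)\le-\tau+\sqrt{d(z,z_0)^2+(\tau+t)^2}.$$
Letting $\tau\to\infty$ gives $\bar d(z,t)=t$. Hence $M=Z\times\{0\}$.
\end{proof}

\section{Flat area-minimizing boundaries in $\Si\times\R$}

In this section we prove Theorem \ref{Flat}. We trap $M$ between vertical translates of its two equidistant hypersurfaces, and use \eqref{tube} to show that these translates are very close to each other. The use of equidistants as sub- and supersolutions goes back to Caffarelli-C\'ordoba \cite{CC} in Euclidean space.

Fix a smooth even function $\Phi$ on $\R$ with $\Phi(s)=\sqrt{1+s^2}$ for $|s|\le1$ and $\frac14\le\Phi''\le1$. For $\xi\in T\Si$ let $\mathbf a(\xi)=\Phi'(|\xi|)\xi/|\xi|$, with $\mathbf a(0)=0$, and consider
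\begin{equation}\label{mod}
\dv\mathbf a(Dv)=0.
\end{equation}
This agrees with \eqref{MSE} for functions with $|Dv|\le1$. The fiber derivative $\mathbf a'(\xi)$ is symmetric with eigenvalues in $[\frac14,1]$. So the Dirichlet problem for \eqref{mod} on a ball, with $W^{1,2}$ data, is solved by minimizing $\int\Phi(|Dv|)$. The weak comparison principle holds, and weak solutions are smooth in the interior.

Call $h\in W^{1,2}_{loc}$ \emph{subelliptic} if $\dv(\cA Dh)\ge0$ weakly for some measurable symmetric $\cA$ with eigenvalues in $[\frac14,1]$. A subsolution of \eqref{mod} minus a supersolution is subelliptic. Since $\Ric\ge0$, a nonnegative subelliptic function on a ball $B_\rho$ satisfies the mean value inequality \cite{SC}
\begin{equation}\label{MV}
\sup_{B_{\rho/2}}h\le C\fint_{B_\rho}h.
\end{equation}
If $v$ solves \eqref{mod}, then $|Dv|^2$ is subelliptic. Indeed, apply the identity
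$$\dv(D_YZ)=Y(\dv Z)+\mathrm{tr}(DZ\circ DY)+\Ric(Y,Z)$$
to $Y=Dv$ and $Z=\mathbf a(Dv)$. It gives
\begin{equation}\label{Boch}
\tfrac12\dv\big(\mathbf a'(Dv)D|Dv|^2\big)=\mathrm{tr}\big(\mathbf a'(Dv)(D^2v)^2\big)+\Ric(Dv,\mathbf a(Dv))\ge0.
\end{equation}

Assume now the hypothesis of Theorem \ref{Flat} with $\ep\le\frac1{100}$, and put
$$M_0=M\cap\big(B_R(p)\times(-R,R)\big).$$
Then $|t|\le\ep R$ for $(y,t)\in M_0$, and every vertical line over $B_R(p)$ meets $M_0$. Fix $y_0\in B_{R/2}(p)$, and write $B_\rho=B_\rho(y_0)$.

\begin{lemma}\label{Step}
There are $\ep_1\in(0,\frac1{100}]$ and $C_1>0$ depending only on $n$ such that the following holds. Let $0<r\le R/2$, $0\le\Lambda\le\ep_1$ and $0<w\le\ep_1r$. Suppose that $v$ solves \eqref{mod} on $B_r$, with
$$|Dv|\le\Lambda,\qquad|t-v(y)|\le w\quad\text{for all }(y,t)\in M_0,\ y\in B_r.$$
Then there is a solution $\tilde v$ of \eqref{mod} on $B_{r/16}$ with
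$$|D\tilde v|\le\Lambda+C_1\frac wr,\qquad|t-\tilde v(y)|\le\frac w{32}\quad\text{for all }(y,t)\in M_0,\ y\in B_{r/16}.$$
\end{lemma}

\begin{proof}
Let $\si=20w\le r/5$. For $y\in B_{r/2}$ define
$$g^+(y)=\max\Big(t'+\sqrt{\si^2-d(y,y')^2}\Big)-\si,\qquad g^-(y)=\min\Big(t'-\sqrt{\si^2-d(y,y')^2}\Big)+\si,$$
where $(y',t')$ runs over the points of $M_0$ with $d(y,y')\le\si$. Then
\begin{equation}\label{trap}
g^-(y)\le t\le g^+(y)\qquad\text{for }(y,t)\in M_0.
\end{equation}
Every competitor satisfies $|t'-v(y)|\le w+\Lambda\si\le2w$. So a maximizer or a minimizer satisfies $\si-\sqrt{\si^2-d(y,y')^2}\le3w$, and hence
\begin{equation}\label{near}
\sqrt{\si^2-d(y,y')^2}>\tfrac45\si,\qquad d(y,y')<\tfrac35\si.
\end{equation}
Thus, near any point, $g^+$ is the maximum of a fixed family of the above functions, all with $d(\cdot,y')\le\frac23\si$. These functions have slope less than $1$. They are uniformly semiconvex, since $d(\cdot,y')^2$ is locally semiconcave uniformly in $y'$. So $g^+$ is locally semiconvex and $|Dg^+|\le1$. Likewise $g^-$ is locally semiconcave and $|Dg^-|\le1$.

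\emph{Step 1: $g^+$ is a weak subsolution and $g^-$ is a weak supersolution of \eqref{mod}.}
By symmetry we consider only $g^+$. Let $z=(y,g^+(y)+\si)$, and let $x=(y',t')$ be a maximizer. The closed ball of radius $\si$ about $z$ lies in $B_R(p)\times(-R,R)$. So $d_M(z)=\si$, and $x\in M^*$ is a nearest point to $z$.

For $\eta>0$, bend $M$ near $x$ away from $z$, by taking the normal graph of $\frac\eta2d(x,\cdot)^2$ on the side which does not contain $z$. This increases the index form of the segment from $x$ to $z$ by $\eta|Y(0)|^2$ on a variation field $Y$. The original index form is nonnegative, and its nonzero null fields have $Y(0)\ne0$. So the bent hypersurface has no focal point on the closed segment. Its parallel hypersurface at distance $\si$ is therefore smooth near $z$. By the Riccati equation, the divergence of its forward unit normal is at most $n\eta$ at $z$. By \eqref{near} this normal points upwards, so the parallel hypersurface is the graph of a smooth function $g_\eta$ with $\dv\mathbf a(Dg_\eta)(y)\ge-n\eta$. Its points near $z$ are within distance $\si$ of $M$, because the normal segments reaching them meet $M$. Hence $g_\eta\le g^++\si$ near $y$, with equality at $y$.

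Letting $\eta\to0$, we find $\dv\mathbf a(Dg^+)\ge0$ wherever $g^+$ is twice differentiable, and so almost everywhere. Now mollify $g^+$ in a chart. By semiconvexity, the values of the operator on the mollifications are locally bounded below and converge almost everywhere to its value on $g^+$. Fatou's lemma gives the weak inequality.

\emph{Step 2: the gap between $g^+$ and $g^-$.}
Let
$$U=\{(y,t)\,|\ y\in B_{r/2},\ g^-(y)-\si<t<g^+(y)+\si\},\qquad\rho=\tfrac r2+\si.$$
By \eqref{near}, the open ball of radius $\si$ about a maximizer contains $\{y\}\times[v(y),g^+(y)+\si)$. The ball about a minimizer contains $\{y\}\times(g^-(y)-\si,v(y)]$. So $U\subset\{d_M<\si\}$, and \eqref{tube} gives
\begin{equation}\label{gapint}
\int_{B_{r/2}}(g^+-g^-+2\si)\le2\si\,\cH^n\big(M_0\cap(B_\rho\times\R)\big).
\end{equation}
Over $B_r$, the set $M_0$ lies in the slab $|t-v(y_0)|\le2\ep_1r$. Apply \eqref{comp} to the cylinder $B_\rho\times(v(y_0)-3\ep_1r,v(y_0)+3\ep_1r)$, perturbed slightly if necessary. Its top and bottom lie on opposite sides of $M$, so only one of them is counted. With the Bishop-Gromov inequality,
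$$\cH^n\big(M_0\cap(B_\rho\times\R)\big)\le(1+12n\ep_1)\cH^n(B_\rho)\le(1+12n\ep_1)(1+40\ep_1)^n\cH^n(B_{r/2}).$$
Hence \eqref{gapint} yields $\fint_{B_{r/2}}(g^+-g^-)\le C\ep_1w$. By Step 1 and \eqref{MV},
$$\kappa:=\sup_{B_{r/4}}(g^+-g^-)\le C\ep_1w\le\frac w{32},$$
once $\ep_1$ is fixed small enough.

\emph{Step 3: the new solution.}
Let $\tilde v$ solve \eqref{mod} on $B_{r/4}$ with $\tilde v-g^+\in W^{1,2}_0(B_{r/4})$. By comparison, $g^+\le\tilde v\le g^-+\kappa$. With \eqref{trap}, we get $|t-\tilde v(y)|\le\kappa$ on the part of $M_0$ over $B_{r/4}$.

In particular $h=\tilde v-v$ satisfies $|h|\le2w$. It solves a linear equation $\dv(\cA Dh)=0$ with $\cA$ as above, so Caccioppoli's inequality gives $\fint_{B_{r/8}}|Dh|^2\le Cw^2/r^2$. By \eqref{Boch}, the function $\max\{|D\tilde v|^2-\Lambda^2,0\}$ is subelliptic, and it is at most $2\Lambda|Dh|+|Dh|^2$. So \eqref{MV} gives
$$\sup_{B_{r/16}}|D\tilde v|^2\le\Lambda^2+C\Lambda\frac wr+C\frac{w^2}{r^2}\le\Big(\Lambda+C_1\frac wr\Big)^2,$$
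as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Flat}]
Let $\ep_0=\ep_1/(2+4C_1)$, $r_j=16^{-j}R/2$ and $w_j=32^{-j}\ep R$. Then $w_j/r_j=2^{1-j}\ep$, and these numbers have sum $4\ep$. Starting from $v_0=0$, Lemma \ref{Step} produces solutions $v_j$ on $B_{r_j}$ such that $|Dv_j|\le4C_1\ep$, and $|t-v_j(y)|\le w_j$ on the part of $M_0$ over $B_{r_j}$. In particular, exactly one point $(y_0,t_0)$ of $M_0$ lies over $y_0$.

Let $(y,t)\in M_0$. If $r_{j+1}\le d(y,y_0)<r_j$, then
$$|t-t_0|\le2w_j+4C_1\ep\,d(y,y_0)\le(64+4C_1)\ep\,d(y,y_0).$$
If $d(y,y_0)\ge R/2$, then $|t-t_0|\le2\ep R\le4\ep\,d(y,y_0)$. Since $y_0\in B_{R/2}(p)$ was arbitrary, the theorem follows.
\end{proof}

\section{Bernstein theorem for minimal graphic functions}

Let $\Si$ have nonnegative Ricci curvature, let $u$ be a minimal graphic function on $\Si$ with $u(p)=0$, and let $M$ be its graph. We denote the last coordinate of $\Si\times\R$ by $s$, and write $B_r=B_r(p)\subset\Si$ and $V(r)=\cH^n(B_r)$.

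\begin{lemma}\label{Ball}
For each $A\ge2$ there is $K>1$, depending only on $n$ and $A$, with the following property. Suppose that $\sup_{B_r}u\ge2Kr$ and
\begin{equation}\label{good}
V(\rho)\le2(\rho/r)^3V(r)\qquad\text{for all }\rho\in[r,Kr].
\end{equation}
Then there is $q\in\Si$ with $d(p,q)\le(A+2)r$ such that $u>Ar$ on $B_{Ar}(q)$.
\end{lemma}

\begin{proof}
By scaling we assume $r=1$. Let $K=4^{m+1}A$, where $m\ge1$ is an integer to be chosen, and let $S=M\cap(B_2\times(K,2K))$. On $B_1$ the function $u$ takes every value in $(0,2K)$. So $B_2\times(K,2K)$ contains at least $K/3$ disjoint unit balls centered at points of $M$ over $B_1$. By \eqref{low} and volume doubling,
\begin{equation}\label{Slow}
\cH^n(S)\ge cKV(1).
\end{equation}
Let $\mu(\rho)$ be the volume of $\{d_M<2A\}\cap(B_\rho\times(-K,4K))$. For $2A\le\rho\le K/2$, the inequalities \eqref{tube}, \eqref{cyl} and \eqref{good} give
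$$\mu(\rho)\le4A\,\cH^n\big(M\cap(B_{2\rho}\times(-2K,5K))\big)\le CA\frac K\rho V(2\rho)\le CAK\rho^2V(1).$$

Let $\eta$ be the function of $d(p,\cdot)$ which equals $1$ on $[0,2A]$, decreases linearly by $1/m$ on $[2^iA,2^{i+1}A]$ for $1\le i\le m$, and vanishes afterwards. Let $\zeta:\R\to[0,1]$ equal $1$ on $[0,3K]$, vanish outside $(-K,4K)$, and satisfy $|\zeta'|\le1/K$. For $\varphi(x,s)=\eta(x)\zeta(s)$ we have
$$\int_{\{d_M<2A\}}|\bn\varphi|^2\le\sum_{i=1}^m\frac{\mu(2^{i+1}A)}{(m2^iA)^2}+\frac{\mu(2^{m+1}A)}{K^2}\le\frac{CAKV(1)}m.$$
Apply Lemma \ref{Key} with $T=A$ on the side $\Om=\{s<u\}$. The part of $S$ where $\cut\le A$ has area at most $CA^2KV(1)/m$. By \eqref{Slow}, if $m$ is large in terms of $n$ and $A$, some $x\in S$ has $\cut(x)>A$.

Write $\gamma_x(A)=(q,s_0)$. Then $d(p,q)\le A+2$ and $s_0\ge K-A\ge A$. The ball of radius $A$ about $(q,s_0)$ lies in $\Om$ and contains $B_A(q)\times\{s_0\}$. So $u>A$ on $B_A(q)$.
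\end{proof}

The main step towards Theorem \ref{Bern} needs only Ricci curvature. Recall that a tangent cone at infinity of $(N,o)$ is a pointed Gromov-Hausdorff limit of $(N,\rho_j^{-1}d,o)$ with $\rho_j\to\infty$.

\begin{theorem}\label{Lin}
Let $\Si=N\times\R^k$, $k\ge0$, have nonnegative Ricci curvature and satisfy \eqref{CUB}. Here $N$ may be compact or a point. Suppose that no tangent cone at infinity of $N$ contains a line through its base point. Then every minimal graphic function $u$ on $\Si$ satisfies
\begin{equation}\label{lin}
\liminf_{r\to\infty}\frac1r\min\Big\{\sup_{B_r}u,\ \sup_{B_r}(-u)\Big\}<\infty.
\end{equation}
\end{theorem}

\begin{proof}
We first show that, for each $K>1$, \eqref{good} holds for arbitrarily large $r$. If not, there are radii $r_i<r_{i+1}\le Kr_i$ along which $V(r_i)/r_i^3$ at least doubles at each step. Then $r_i\to\infty$, and $2^i\ge(r_i/r_0)^\de$ with $\de=\log2/\log K$. So $V(r)/r^{3+\de}$ has a positive lower bound for $r\ge r_0$, contrary to \eqref{CUB}.

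Suppose that \eqref{lin} fails, and normalize $u(p)=0$. For each integer $j\ge2$, we may then apply Lemma \ref{Ball} with $A=j$ to both $u$ and $-u$, at a common radius $r\ge1$. We obtain $T_j\to\infty$ and points $q_j^\pm$ with
\begin{equation}\label{two}
d(p,q_j^\pm)\le(1+2/j)T_j,\qquad\pm u>T_j\ \text{ on }B_{T_j}(q_j^\pm).
\end{equation}
The two balls are disjoint, so $d(q_j^+,q_j^-)\ge2T_j$.

Write $p=(o,0)$ and $q_j^\pm=(y_j^\pm,z_j^\pm)\in N\times\R^k$. Along a subsequence,
$$d(o,y_j^\pm)/T_j\to\alpha^\pm,\qquad d(y_j^+,y_j^-)/T_j\to\alpha,\qquad z_j^\pm/T_j\to e^\pm.$$
The vectors $(\alpha^+,e^+)$ and $(\alpha^-,-e^-)$ in $\R^{1+k}$ have length at most $1$, and
$$4\le\alpha^2+|e^+-e^-|^2\le(\alpha^++\alpha^-)^2+|e^+-e^-|^2\le4.$$
So they are equal unit vectors, and $\alpha=\alpha^++\alpha^-$. In particular,
$$E_j:=d(o,y_j^+)+d(o,y_j^-)-d(y_j^+,y_j^-)=o(T_j).$$

Assume $\alpha^+>0$. Choose $\rho_j\to\infty$ with $E_j/\rho_j\to0$ and $\rho_j/T_j\to0$, and join $o$ to $y_j^\pm$ by minimizing geodesics. The points at distances $\tau^\pm$ from $o$ on these geodesics are at least $\tau^++\tau^--E_j$ apart. So, after rescaling by $\rho_j^{-1}$, the two geodesics subconverge to a line through the base point of a tangent cone at infinity of $N$. This is excluded. Hence $\alpha^\pm=0$, $k\ge1$, and $e^+=-e^-$ is a unit vector.

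Write $\Si=\Si'\times\R$, where the last coordinate $t$ is in the direction $e^+$, and $p=(p',0)$. There are positive $\eta_j\to0$ with $d(q_j^\pm,(p',\pm T_j))\le\eta_jT_j$. Put $R_j=\sqrt{\eta_j}\,T_j$ and $\ep_j=2\sqrt{\eta_j}$. If $d(x',p')<R_j$ and $\ep_jR_j<t<R_j$, then
$$d(x',p')^2+(T_j-t)^2<T_j^2-2T_jt+2R_j^2<(1-\eta_j)^2T_j^2.$$
Thus $(x',\pm t)\in B_{T_j}(q_j^\pm)$, and \eqref{two} gives $u(x',t)>R_j$ and $u(x',-t)<-R_j$.

Now regard $\Si\times\R$ as $Y\times\R$, where $Y=\Si'\times\R$ has coordinates $(x',s)$ and $t$ is the height. Let $B'_j$ be the ball of radius $R_j$ about $(p',0)$ in $Y$. We have shown that
$$B_j'\times(\ep_jR_j,R_j)\subset\{s<u\},\qquad B'_j\times(-R_j,-\ep_jR_j)\subset\{s>u\}.$$
By Theorem \ref{Flat}, near $(p,0)$ the hypersurface $M$ is a graph over $Y$ with Lipschitz constant at most $C_0\ep_j$, for every large $j$. So its tangent space at $(p,0)$ is $\ker dt$, which contains $\partial_s$. This is impossible for the graph of the smooth function $u$.
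\end{proof}

We need two known results for complete $\Si$ of nonnegative sectional curvature. First, by \cite[Theorem 4.1]{RSS}, a nonnegative solution of \eqref{MSE} on $B_R(x)$ satisfies
\begin{equation}\label{grad}
|Du(x)|\le C\exp\big(Cu(x)^2/R^2\big).
\end{equation}
Second, the conclusion of Theorem \ref{Bern} holds whenever $u$ has at most linear growth on one side \cite[Theorem 6(i) and Corollary 10]{CGMR}.

\begin{proof}[Proof of Theorem \ref{Bern}]
By the splitting theorem, $\Si=N\times\R^k$, where $N$ contains no line. Suppose that a tangent cone at infinity of $(N,o)$ contains a line through its base point. Then there are two sequences of minimizing geodesics from $o$, with lengths tending to infinity, whose endpoints have comparison angle at $o$ tending to $\pi$. By Toponogov's theorem, the comparison angle does not decrease when the geodesics are shortened. So their limit rays form a line in $N$, a contradiction.

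Hence Theorem \ref{Lin} applies. After changing the sign of $u$ if necessary, there are $\Lambda>0$ and $r_j\to\infty$ with $u\ge-\Lambda r_j$ on $B_{r_j}$. For fixed $x$, apply \eqref{grad} to $u+\Lambda r_j$ on $B_{r_j/2}(x)$ and let $j\to\infty$. This gives $|Du(x)|\le Ce^{4C\Lambda^2}$ for every $x$. So $u$ has at most linear growth, and the result of \cite{CGMR} finishes the proof.
\end{proof}

\section{Examples}

In this section we prove Theorem \ref{Ex}. Each example has a small parameter $\de>0$, which is chosen last. The constants $c$, $C$ and those in $O(\cdot)$ may depend on the other parameters. Except in the bounds for $V(r)$, they do not depend on $\de$.

\begin{proof}[Proof of (i)]
We use a warped product, in the spirit of Kasue-Washio \cite{KW}. Choose a smooth $f$ with $f''<0$ on $(0,\infty)$, $f=\sin\rho$ near $0$, and $f^2=\rho(\log\rho)^{1+\ep}$ for large $\rho$. The metric $g_\Gamma=d\rho^2+f^2g_{S^2}$ on $\Gamma=\R^3$ has $\Ric_\Gamma\ge-f''/f\ge c(1+\rho)^{-2}$. Let $\psi$ be a radial function with
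$$\psi'(\rho)=-f(\rho)^{-2}\int_0^\rho e^{-\tau^2}f(\tau)^2\,d\tau.$$
Then $\Delta\psi=-e^{-\rho^2}$ and $|D^2\psi|\le C(1+\rho)^{-2}$. Also $\psi$ is bounded, because $\int^\infty f^{-2}<\infty$.

The Ricci tensor of $g_\Gamma+(1+\de\psi)^2dt^2$ on $\Gamma\times\R$ has the two diagonal blocks
$$\Ric_\Gamma-\frac{\de D^2\psi}{1+\de\psi}\qquad\text{and}\qquad-\frac{\de\Delta\psi}{1+\de\psi}.$$
Both are positive for small $\de$. The metric is bi-Lipschitz to the product, so it is complete and $V(r)\le Cr^2f(r)^2$. The slice $\{t=0\}$ is calibrated by the volume form of $\Gamma$, so it is area-minimizing.
\end{proof}

In the remaining examples, $t\in\R$ and $\rho\ge0$ are coordinates, and
$$R=\sqrt{1+t^2+\rho^2},\qquad L=\log R.$$

\begin{proof}[Proof of (iii) and (iv)]
Let $N$ be $\R^2$ with the metric $g_N=d\rho^2+f(\rho)^2d\theta^2$ and curvature $K_N=-f''/f$. For a positive function $a$ on $\R\times N$, put
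$$g=a^2dt^2+b^2g_N,\qquad b^4=1+a^2.$$
For $u=t$ we have $|Du|=1/a$ and $Du/\sqrt{1+|Du|^2}=(ab^2)^{-1}\partial_t$. The volume form of $g$ is $ab^2$ times that of $g_0=dt^2+g_N$. So \emph{$u=t$ solves \eqref{MSE} for every choice of $a$}.

We take $f(0)=0$ and
\begin{align*}
&\text{for (iii):}&&f'=(1+\rho^2)^{-(1-\gamma)/2},&&a=\de R^{-\mu},&&\gamma\in(0,1),\ \mu=\de;\\
&\text{for (iv):}&&f'=\tfrac12+\tfrac12(1+\rho^2)^{-1/8},&&a=\de(1+\de R^{-\mu}),&&\gamma=\tfrac12,\ \mu=\tfrac14.
\end{align*}
In both cases $\gamma\le\rho f'/f\le1$; in case (iii) the lower bound follows from $(\rho f')'\ge\gamma f'$. Moreover $K_N\ge\gamma(1-\gamma)R^{-2}$ in case (iii), and $K_N\ge\frac18R^{-9/4}$ in case (iv).

Regard $a$ as a function of $L$, and define $q>0$ by $da/dL=-qa$. Then $d^2a/dL^2=\mu qa$. We have $q=\de$ in case (iii), and $q\le\de R^{-1/4}$ in case (iv). So for small $\de$,
\begin{equation}\label{qK}
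a\le2\de,\qquad q\le\de,\qquad\mu\le\gamma/2,\qquad qR^{-2}\le C\de K_N.
\end{equation}
With respect to $g_0$ we have $|D_0L|\le R^{-1}$, $|D_0^2L|\le CR^{-2}$, and
$$\Delta_0L=\frac{2+\rho f'/f}{R^2}-\frac{2(R^2-1)}{R^4}\ge\frac\gamma{R^2}.$$
It follows that
\begin{equation}\label{aest}
|D_0a|\le\frac{qa}R,\qquad|D_0^2a|\le\frac{Cqa}{R^2},\qquad-\frac{\Delta_0a}a=q\big(\Delta_0L-\mu|D_0L|^2\big)\ge\frac{\gamma q}{2R^2}.
\end{equation}

The slices $\{t=\text{const}\}$ have unit normal $\nu=a^{-1}\partial_t$. They are umbilic, with principal curvature $h=b_t/(ab)=a_t/(2b^4)$. Let $\hat D$ be their connection, and let $\xi$ be a unit vector tangent to a slice. The Riccati, Codazzi and Gauss equations, together with \eqref{aest}, give
\begin{align*}
\Ric(\nu,\nu)&=-\frac{\Delta_Na}{ab^2}-\frac{2h_t}a-2h^2=-\frac{\Delta_0a}a+O(\de^2qR^{-2}),\\
\Ric(\nu,\xi)&=-\xi(h)=O(\de qR^{-2}),\\
\Ric(\xi,\xi)&=\frac{K_N-\Delta_N\log b}{b^2}-\frac{\hat D^2a(\xi,\xi)}a-\frac{h_t}a-2h^2=\frac{K_N}{b^2}+O(qR^{-2}).
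\end{align*}
By \eqref{qK} and \eqref{aest}, the first and third lines are at least $\gamma q/(4R^2)$ for small $\de$, and they dominate the second. So $\Ric>0$.

In case (iv), $\de\le a\le2\de$ and $\rho/2\le f\le\rho$. So $g$ is bi-Lipschitz to the Euclidean metric, and $|Du|\le1/\de$.

In case (iii), the functions $\rho$ and $R^{1-\de}$ are Lipschitz for $g$. So $g$ is complete, and the ball of large radius $r$ about the origin lies in $\{\rho\le r,\ |t|\le Cr^{1/(1-\de)}\}$. Since $f\le\rho^\gamma/\gamma$, we get $V(r)\le Cr^{1+\gamma+1/(1-\de)}$. The exponent is less than $2+\ep$ for small $\gamma$ and $\de$. Finally, the point of the axis at which $u=t>0$ is within distance $t^{1-\de}$ of the origin, so $u$ grows superlinearly.
\end{proof}

\begin{proof}[Proof of (ii)]
Fix $\beta\in(0,\frac14)$ with $1-4\beta<\ep$. On $\R\times\R^3$, with $\rho$ the Euclidean norm on $\R^3$, put
\begin{equation}\label{metric}
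\begin{gathered}
\lambda=\frac{3\de}{4\beta},\qquad\ell=\de R^\lambda,\qquad y=\frac{\rho^2}{\ell^2+\rho^2},\qquad F=\rho(1-y)^\beta,\\
g=R^{-2\de}\big(dt^2+d\rho^2+F^2g_{S^2}\big).
\end{gathered}
\end{equation}
This metric is smooth, since $F/\rho$ is a smooth function of $(t,\rho^2)$ equal to $1$ on the axis. It is complete, since $R^{1-\de}$ is Lipschitz. We check in the appendix that its sectional curvature is positive. Its volume density is $R^{-4\de}F^2\le R^{2-4\beta}$. So $V(r)\le Cr^{(4-4\beta)/(1-\de)}\le Cr^{3+\ep}$ for small $\de$.

We find the solution between two barriers, following the general scheme of \cite{BDG,DJX1}. Let $u=U(t,\rho)/\de$, and let $\partial$ be the Euclidean gradient in $(t,\rho)$. Put $a=\de R^{-\de}$, $P=a^2+|\partial U|^2$ and $m=R^{-3\de}F^2$. Then
\begin{equation}\label{logm}
d\log m=(2-4\beta y)\frac{d\rho}\rho-3\de(1-y)\,dL.
\end{equation}
The left side of \eqref{MSE} is a positive multiple of $\partial\cdot(mP^{-1/2}\partial U)$, and hence of
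\begin{align*}
Q(U)={}&(P-U_\rho^2)U_{\rho\rho}+(a^2+U_\rho^2)U_{tt}-2U_tU_\rho U_{t\rho}\\
&+P(2-4\beta y)\frac{U_\rho}\rho+\de\big(a^2-3(1-y)P\big)\langle\partial L,\partial U\rangle.
\end{align*}
On $\{t>0\}$ define
$$Z=\tfrac12tR^{-2\de},\qquad G=\de tR^{-2-2\de},\qquad\kappa=\de^{3/2}tR^{-3/2},\qquad\si=\sqrt{\de^2+\rho^2},$$
$$U^+=t+Z,\qquad U^-=t-Z+\kappa\si.$$
For small $\de$ we have $t/2\le U^-\le t\le U^+\le3t/2$, as well as $GR\le\de$ and $\kappa/R\le\de^{1/2}G$. Direct differentiation gives $Z_\rho=-G\rho$ and
\begin{equation}\label{Z}
Z_{\rho\rho}+(2-4\beta y)\frac{Z_\rho}\rho=-G\Big(3-4\beta y-(2+2\de)\frac{\rho^2}{R^2}\Big)\le-(1-4\beta-2\de)G.
\end{equation}
Since $\si\le R$ and $\si_{\rho\rho}\ge0$, we also have
\begin{equation}\label{ks}
(\kappa\si)_{\rho\rho}\ge-\frac{C\kappa}R,\qquad\frac{(\kappa\si)_\rho}\rho\ge\frac\kappa\si-\frac{C\kappa}R.
\end{equation}
Both $U=U^+$ and $U=U^-$ satisfy
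$$\tfrac13\le U_t\le\tfrac32,\qquad U_\rho=O(GR),\qquad U_{tt}=O(G),\qquad U_{t\rho}=O(\de/R).$$
Therefore $\frac19\le P\le3$, $0\le\langle\partial L,\partial U\rangle\le2t/R^2$, and
$$Q(U)=(P-U_\rho^2)U_{\rho\rho}+P(2-4\beta y)\frac{U_\rho}\rho-3\de(1-y)P\langle\partial L,\partial U\rangle+O(\de G).$$
Using \eqref{Z}, \eqref{ks} and $Z_{\rho\rho}=O(G)$, we obtain
\begin{align*}
Q(U^+)&\le-P(1-4\beta-2\de)G+C\de G,\\
Q(U^-)&\ge P(1-4\beta-2\de)G-C\de^{1/2}G+P\Big(\frac\kappa\si-\frac{6\de(1-y)t}{R^2}\Big).
\end{align*}
The last bracket is nonnegative for small $\de$, because $1-y\le\ell/\si=\de R^\lambda/\si$. So $Q(U^+)\le0\le Q(U^-)$ on $\{t>0\}$.

Let $\varrho=\sqrt{t^2+\rho^2}$. The level sets of $\varrho$ have area density $\varrho m$, which increases along the normal direction $\partial_\varrho$ by \eqref{logm}. So the domains $\{\varrho<j\}$ are strictly mean convex. On a bounded smooth mean convex domain with $\Ric\ge0$, the Dirichlet problem for \eqref{MSE} with smooth data is uniquely solvable \cite{Sp}. Let $u_j$ be the solution on $\{\varrho<j\}$ with boundary values $t/\de$. By uniqueness it is odd in $t$. Comparison on $\{\varrho<j,\ t>0\}$ then gives $U^-\le\de u_j\le U^+$ there. By \eqref{grad} and elliptic regularity, a subsequence converges to a minimal graphic function $u$. It satisfies $\de u\ge t/2$ for $t>0$, so it is not constant.
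\end{proof}

\section{Appendix}

We verify that the metric \eqref{metric} has positive sectional curvature for small $\de$. Put $\psi=-\de L$, $\omega=\log F$ and $w=e^\psi F$. Off the axis, $g=g_2+w^2g_{S^2}$ with $g_2=e^{2\psi}(dt^2+d\rho^2)$. The eigenvalues of its curvature operator are the Gauss curvature of $g_2$, the two eigenvalues of $-D^2w/w$, and $(1-|Dw|^2)/w^2$, where $D$ refers to $g_2$. The Gauss curvature is $2\de R^{2\de-4}>0$.

We will use $\rho^2/R^2\le2y$, together with
$$dy=2y(1-y)\Big(\frac{d\rho}\rho-\lambda\,dL\Big),\qquad d\omega=(1-2\beta y)\frac{d\rho}\rho+\frac{3\de}2y\,dL.$$
First,
$$|Dw|^2=F^2|\partial\psi+\partial\omega|^2\le\big(1-2\beta y+O(\de y)\big)^2+O(\de^2y)<1.$$
Next, the components of $D^2w/w$ in the coordinates $(t,\rho)$ are
$$H_{ij}=\psi_{ij}-\psi_i\psi_j+\omega_{ij}+\omega_i\omega_j+\langle\partial\psi,\partial\psi+\partial\omega\rangle I_{ij},$$
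where $I$ is the identity matrix. With $\tau=t^2/R^2$ we have $L_{tt}=(1-2\tau)/R^2$ and $L_\rho=\rho/R^2$. Hence
\begin{align*}
R^2H_{tt}&=-\de\Big((1-2\tau)\big(1-\tfrac32y\big)+1-2\beta y\Big)+O(\de^2y),\\
\rho^2H_{\rho\rho}&=-2\beta y\big(1-2\beta y+2(1-y)\big)+O(\de y),\\
\rho RH_{t\rho}&=O(\de y).
\end{align*}
Since $\beta<\frac14$, the bracket in the first line equals
$$(1-\tau)\Big(2-\big(\tfrac32+2\beta\big)y\Big)+\tau\big(\tfrac32-2\beta\big)y\ \ge\ \big(\tfrac12-2\beta\big)y.$$
So $H_{tt}\le-c\de y/R^2$ and $H_{\rho\rho}\le-cy/\rho^2$, while $H_{t\rho}^2\le C\de^2y^2/(\rho R)^2$. Thus $(H_{ij})$ is negative definite for small $\de$, and the curvature operator is positive off the axis.

On the axis, the $O(3)$-symmetry leaves only two eigenvalues. They are the limits of the Gauss curvature of $g_2$ and of $-e^{-2\psi}H_{\rho\rho}$. Both are positive, since $y/\rho^2\to\ell^{-2}$ as $\rho\to0$.

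\end{document}
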